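\documentclass[12pt]{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}{Problem}

\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\gap}{\operatorname{gap}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\fk}{\mathfrak k}

\begin{document}

\title{NIELSEN MOVES AND SPECTRAL GAP FOR COMPACT GROUPS}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{\bf Introduction}

We prove that the automorphism group of the free group of rank three acts with a spectral gap on the triples of elements of any compact connected group, and that the gap is bounded below by an absolute constant. The argument also covers every higher rank and disconnected groups.

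Let $K$ be a compact group and $F_n$ the free group of rank $n$. The group $\Aut(F_n)$ acts on $K^n=\Hom(F_n,K)$ by precomposition and preserves the Haar probability measure. It therefore acts unitarily on $L^2(K^n)$ by $(\gamma f)(x)=f(x\circ\gamma)$. Let $S_n$ be the set of the $4n(n-1)$ \emph{Nielsen moves}
$$
x_i\mapsto x_j^{\pm1}x_i,\qquad x_i\mapsto x_ix_j^{\pm1}\qquad(i\neq j),
$$
each of which fixes the other coordinates. They generate a subgroup $\Gamma_n$ of index two in $\Aut(F_n)$. The random walk they define is the \emph{product replacement walk}, with Markov operator
$$
M=\frac1{|S_n|}\sum_{s\in S_n}s .
$$
We write $\gap(K,n)$ for the bottom of the spectrum of $1-M$ on the space $L^2_0(K^n)$ of functions of mean zero.

The group $\Gamma_2$ preserves the conjugacy class of $[x_1,x_2]$, so for $n=2$ the action is not ergodic unless $K$ is abelian. For $n\geq3$, ergodicity was proved by Goldman \cite{Gol07} for $\SU(2)$ and by Gelander \cite{Gel08} for all compact connected Lie groups. Orbit closures and invariant measures are studied in \cite{CDM26} and \cite{NO26}. We are concerned with the quantitative form of ergodicity; see Fisher \cite{Fis06} and Lubotzky \cite[\S8]{Lub11} for the background, and Lubotzky and Pak \cite{LP01} for finite groups.

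\begin{problem}\label{prob}
Let $K$ be a compact connected Lie group and $n\geq3$. Is $\gap(K,n)$ positive, and is it bounded below independently of $K$?
\end{problem}

For $n\geq4$ a positive answer follows from ergodicity together with property (T) for $\Aut(F_n)$, which was established with computer assistance in \cite{KNO19}, \cite{KKN21} and \cite{Nit20}. This route is closed for $n=3$. The group $\Aut(F_3)$ does not have property (T) \cite{McC89}, and it even has a subgroup of finite index which maps onto a non-abelian free group \cite{GL09}. When $K$ is a torus, $\Gamma_3$ acts through $\SL_3(\mathbb Z)$ and property (T) of that group applies. To our knowledge the case $n=3$ was open for every non-abelian $K$, including $\SU(2)$. We settle it.

\begin{theorem}\label{t1}
There is an absolute constant $\kappa>0$ such that, for every nontrivial compact connected group $K$ and every $n\geq3$,
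$$
\frac{\kappa}{n}\leq\gap(K,n)\leq\frac1n .
$$
\end{theorem}

For example, the product replacement walk on three $N\times N$ unitary matrices has relaxation time bounded independently of $N$.

Theorem \ref{t1} is a special case of an inequality in which $K$ may be disconnected and the functions may have arbitrary coefficients. Given a unitary representation $\sigma$ of $\Gamma_n$ on a Hilbert space $V$, let $\Gamma_n$ act on $L^2(K^n;V)=L^2(K^n)\otimes V$ by
$$
(\gamma f)(x)=\sigma(\gamma)f(x\circ\gamma).
$$
Let $K^\circ$ be the identity component of $K$, and let $\Pi_i$ be the operator which averages over $K^\circ$ in the $i$-th variable. Then $\Pi=\Pi_1\cdots\Pi_n$ is the orthogonal projection onto the functions on $(K/K^\circ)^n$. Its range is invariant, so it commutes with $\Gamma_n$.

\begin{theorem}\label{t2}
Put $\varepsilon_0=10^{-48}$. For every compact group $K$, every $n\geq3$, every unitary representation $(\sigma,V)$ of $\Gamma_n$ and every $f\in L^2(K^n;V)$,
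$$
\sum_{s\in S_n}\|sf-f\|^2\ \geq\ \frac{\varepsilon_0^2(n-1)}{6}\sum_{i=1}^n\|f-\Pi_if\|^2\ \geq\ \frac{\varepsilon_0^2(n-1)}{6}\,\|f-\Pi f\|^2 .
$$
\end{theorem}

Thus every almost invariant vector comes from the group of components. We have not tried to optimize $\varepsilon_0$. The proof needs little beyond the Peter--Weyl theorem. It uses neither ergodicity nor property (T), so it also gives a new proof of the theorems of Goldman and Gelander, and a proof without computers for $n\geq4$.

The paper is organized as follows. The essential case is $n=3$. In Section \ref{s2} we measure the frequency of a function of $(a,b,c)\in K^3$ in each variable by a Casimir operator. We then single out twelve elements of $\Gamma_3$ which preserve the frequency in $c$.

Section \ref{s3}, \emph{the drift}, contains the main point, which is the exact identity \eqref{drift}. It says that on average these twelve elements raise the frequency in $(a,b)$ by a conserved amount, and that this amount is at least a third of the frequency in $c$.

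In Section \ref{s4}, \emph{the escape}, we deduce that an almost invariant function has little mass where the frequency in $c$ is the largest of the three. The test function used there is an operator version of those that Lamperti \cite{Lam63} used for processes on a half line with small drift.

Since one of the three frequencies has to be the largest, the theorems follow in Section \ref{s5}. The device of freezing the largest coordinate in order to make another one larger is familiar. It occurs in the work of Burger \cite{Bur91} and Shalom \cite{Sha99} on relative property (T), and, with multiplicative orders in place of frequencies, in that of Bourgain, Gamburd and Sarnak \cite[\S4]{BGS16}. Growth of frequencies on average is also behind the microlocal estimates of DeWitt and Dolgopyat \cite{DD25} for random diffeomorphisms of a fixed manifold. Our bound is uniform in $K$ because \eqref{drift} has no lower order terms.

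\section{Preliminaries}\label{s2}

In Sections \ref{s2}--\ref{s4} we take $n=3$, we fix $(\sigma,V)$, and $K$ is a compact Lie group, not necessarily connected. Fix an $\Ad(K)$-invariant inner product on its Lie algebra $\fk$ and an orthonormal basis $(e_k)$.

\subsection{The Casimir operators}
For an irreducible representation $\pi$ of $K^3$, let $\cM_\pi$ be the finite dimensional space spanned by its matrix coefficients. We call $\cM_\pi\otimes V$ a \emph{block} and work on the algebraic direct sum
$$
\cD=\bigoplus_\pi\cM_\pi\otimes V .
$$
By the Peter--Weyl theorem the sum is orthogonal and dense in $L^2(K^3;V)$. It is invariant under $\Gamma_3$, since a matrix coefficient evaluated at a word in $a,b,c$ is a polynomial in matrix coefficients of $a$, $b$ and $c$.

For $X\in\fk$ put
$$
L_a(X)f=\frac{d}{dt}\Big|_{t=0}f(e^{tX}a,b,c),\qquad
R_a(X)f=\frac{d}{dt}\Big|_{t=0}f(ae^{tX},b,c),
$$
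and define $L_b,R_b,L_c,R_c$ in the same way. These operators are skew-symmetric. They preserve each block and act on it through the factor $\cM_\pi$. For a fixed $X$, all six commute with one another.

If $P$ and $P'$ are real linear combinations of $L_a,\dots,R_c$, we write
$$
P\cdot P'=-\sum_kP(e_k)P'(e_k),\qquad |P|^2=P\cdot P .
$$
The product is bilinear, and $P\cdot P'=P'\cdot P$ is a symmetric operator. Denoting by $Pf$ the vector with components $P(e_k)f$, we have
\begin{equation}\label{energy}
\langle|P|^2f,f\rangle=\sum_k\|P(e_k)f\|^2=\|Pf\|^2 .
\end{equation}
Any real linear combination of such products is diagonalizable on each block. So its eigenspaces span $\cD$, any function of it is defined on $\cD$, and no question of domains arises below. Inequalities between operators are meant as inequalities between quadratic forms on $\cD$.

If $\rho$ is an irreducible representation of $K$, then $\sum_kd\rho(e_k)^2$ commutes with $\rho(K)$ and is therefore a scalar. It follows that
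$$
\Delta_a=|L_a|^2=|R_a|^2,\qquad\Delta_b=|L_b|^2=|R_b|^2,\qquad\Delta_c=|L_c|^2=|R_c|^2
$$
act on each block by nonnegative scalars, the \emph{frequencies} of the block. In particular they commute with all the operators above, and with left and right translations. By \eqref{energy}, the blocks on which all three frequencies vanish are those consisting of locally constant functions. These blocks span the range of $\Pi$.

\subsection{The twelve moves}
For each of the four symbols $g\in\{a,a^{-1},b,b^{-1}\}$ consider the three substitutions
\begin{equation}\label{moves}
(a,b,c)\ \longmapsto\
\begin{cases}
(a,\ b,\ gc),\\
(gag^{-1},\ gbg^{-1},\ c),\\
(gag^{-1},\ gbg^{-1},\ gc).
\end{cases}
\end{equation}
Conjugation by $g$ fixes one of $a$ and $b$, so each substitution is a product of at most three Nielsen moves. Let $\cT\subset\Gamma_3$ be the set of these twelve elements. Each $T\in\cT$ acts on $\cD$ by the substitution followed by $\sigma(T)$. The factor $\sigma(T)$ commutes with all our differential operators, so we omit it when computing derivatives.

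Put
$$
C_a=L_a-R_a,\qquad C_b=L_b-R_b,\qquad C=C_a+C_b,\qquad E=L_c,\qquad J=C+E,
$$
and
\begin{equation}\label{defs}
\Delta=\Delta_a+\Delta_b,\qquad\Lambda=|E|^2+|J|^2 .
\end{equation}
Note that $\Lambda\geq|E|^2=\Delta_c$.

\begin{lemma}\label{conserved}
Every $T\in\cT$ commutes with $\Lambda$.
\end{lemma}

\begin{proof}
Each of the maps \eqref{moves} commutes, for all $h\in K$, with
$$
(a,b,c)\mapsto(a,b,ch)\qquad\text{and}\qquad(a,b,c)\mapsto(hah^{-1},hbh^{-1},hc).
$$
Taking $h=e^{tX}$ and differentiating, we see that $T$ commutes with $R_c(X)$ and with $J(X)$. Hence it commutes with $\Lambda=|R_c|^2+|J|^2$.
\end{proof}

\section{Drift}\label{s3}

For $T\in\cT$ write $\Delta_T=T^{-1}\Delta T$. We first compute these operators.

\begin{lemma}\label{conj}
The six operators $\Delta_T$ with $g=a^{\pm1}$ are
\begin{equation}\label{six}
\Delta_b+|L_a+Y|^2\quad\text{and}\quad\Delta_b+|R_a-Y|^2,\qquad Y\in\{E,\ C_b,\ C_b+E\}.
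\end{equation}
The six with $g=b^{\pm1}$ are obtained by interchanging $a$ and $b$.
\end{lemma}

\begin{proof}
Write $y=(b,c)$, and let $h*y$ denote one of the three left actions
$$
(b,hc),\qquad(hbh^{-1},c),\qquad(hbh^{-1},hc)
$$
of $K$ on $K^2$. The derivative of $f(a,e^{tX}*y)$ at $t=0$ is $Y(X)f$, with $Y=E$, $C_b$ and $C_b+E$ respectively. The moves in question are given by $(Tf)(a,y)=f(a,a^{\pm1}*y)$. For fixed $a$ they act on $y$ by two-sided translations, so they commute with $\Delta_b$.

If $g=a$, then
$$
L_a(X)Tf=\frac{d}{dt}\Big|_{t=0}f\big(e^{tX}a,\ e^{tX}*(a*y)\big)=T\big(L_a(X)+Y(X)\big)f,
$$
and so $T^{-1}\Delta_aT=|L_a+Y|^2$. If $g=a^{-1}$, then
$$
R_a(X)Tf=\frac{d}{dt}\Big|_{t=0}f\big(ae^{tX},\ e^{-tX}*(a^{-1}*y)\big)=T\big(R_a(X)-Y(X)\big)f,
$$
and so $T^{-1}\Delta_aT=|R_a-Y|^2$.
\end{proof}

\begin{proposition}\label{pdrift}
On $\cD$ we have
\begin{equation}\label{drift}
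\sum_{T\in\cT}(\Delta_T-\Delta)=4\Lambda .
\end{equation}
\end{proposition}

\begin{proof}
For a given $Y$, the two operators in \eqref{six} contribute
$$
2|Y|^2+2L_a\cdot Y-2R_a\cdot Y=2|Y|^2+2\,C_a\cdot Y
$$
to the left side. Summing over the three values of $Y$ gives
$$
4|E|^2+4|C_b|^2+4\,C_b\cdot E+4\,C_a\cdot(C_b+E)=4|E|^2+4\,C\cdot C_b+4\,C\cdot E .
$$
The moves with $g=b^{\pm1}$ contribute the last expression with $C_a$ in place of $C_b$. The total is
$$
8|E|^2+4|C|^2+8\,C\cdot E=4|E|^2+4|C+E|^2=4\Lambda .
$$
\end{proof}

The four Nielsen moves in the first line of \eqref{moves} contribute $4|E|^2+2\,C\cdot E$, which has no definite sign. The other eight moves are there to complete the square.

Next we bound the effect of a single move. Let $\cD^\lambda\subset\cD$ be the eigenspace of $\Lambda$ with eigenvalue $\lambda$. It is invariant under $\Delta$, and by Lemma \ref{conserved} under $T^{\pm1}$ for every $T\in\cT$.

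\begin{lemma}\label{step}
Let $\lambda>0$ and $T\in\cT$. Then $\cD^\lambda$ is an orthogonal direct sum of joint eigenspaces of $\Delta$ and $\Delta_T$. If $\lambda u$ and $\lambda v$ are their eigenvalues on one of these spaces, then $u,v\geq0$ and
$$
|\sqrt v-\sqrt u|\leq\sqrt2 .
$$
\end{lemma}

\begin{proof}
By Lemma \ref{conj}, the operators $\Lambda$, $\Delta$ and $\Delta_T$ act on each block through nonnegative symmetric operators on $\cM_\pi$. The operator $\Delta$ is a scalar there, and $\Lambda$ commutes with $\Delta_T$ by Lemma \ref{conserved}. This gives the decomposition.

By symmetry we may assume that $g=a^{\pm1}$. We have
\begin{align*}
L_a+C_b&=R_a+C,& L_a+C_b+E&=R_a+J,\\
R_a-C_b&=L_a-C,& R_a-C_b-E&=L_a-J.
\end{align*}
So in all six cases of \eqref{six},
$$
\Delta=|L_b|^2+|P|^2,\qquad\Delta_T=|L_b|^2+|P+Z|^2,
$$
with $P\in\{L_a,R_a\}$ and $Z\in\{\pm E,\pm C,\pm J\}$. Let $f\in\cD^\lambda$ be a joint eigenvector of norm one. By \eqref{energy}, $\sqrt{\lambda u}$ and $\sqrt{\lambda v}$ are the norms of the vectors $(L_bf,\,Pf)$ and $(L_bf,\,Pf+Zf)$. They differ by at most $\|Zf\|$. Since $C=J-E$ and $\|Ef\|^2+\|Jf\|^2=\lambda$, we have
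$$
\|Zf\|\leq\|Ef\|+\|Jf\|\leq\sqrt{2\lambda}.
$$
\end{proof}

\section{Escape}\label{s4}

By Section \ref{s3}, the quantity $\sqrt{\Delta/\Lambda}$ behaves like a process with bounded steps whose square has constant positive drift. Such a process spends a vanishing proportion of its time near the origin. We prove the corresponding operator statement with a bounded test function. The operators $\Delta_T$ need not commute with one another, but each commutes with $\Delta$, and this is enough.

\begin{lemma}\label{test}
Let $0<\eta<1$. Define $\psi(u)=1$ for $0\leq u\leq2$ and
$$
\psi(u)=\max\{0,\ 1-\eta\log(u/2)\}\qquad\text{for }u\geq2,
$$
and put $\varphi(u)=\int_0^u\psi(t)\,dt$. Then $0\leq\varphi\leq2\eta e^{1/\eta}$. If $u,v\geq0$ and $|\sqrt v-\sqrt u|\leq\sqrt2$, then
\begin{equation}\label{taylor}
\varphi(v)-\varphi(u)\geq\psi(u)(v-u)-9\eta .
\end{equation}
\end{lemma}

\begin{proof}
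The function $\psi$ vanishes beyond $2e^{1/\eta}$, and its integral is $2\eta(e^{1/\eta}-1)$. It is Lipschitz, with $|\psi'(t)|\leq\eta/\max(t,2)$ almost everywhere. Let $r$ be the larger of $\sqrt2$ and $\min(\sqrt u,\sqrt v)$. Then $|\psi'|\leq\eta/r^2$ between $u$ and $v$, while
$$
|v-u|=|\sqrt v-\sqrt u|\,(\sqrt u+\sqrt v)\leq\sqrt2\,(2r+\sqrt2)\leq3\sqrt2\,r .
$$
The remainder in Taylor's formula is therefore at most $\frac12\cdot\frac{\eta}{r^2}\cdot18r^2=9\eta$ in absolute value.
\end{proof}

Let $Q_c$ be the orthogonal projection onto the sum of the blocks whose frequencies satisfy
$$
\Delta_c>0,\qquad\Delta_c\geq\Delta_a,\qquad\Delta_c\geq\Delta_b .
$$

\begin{proposition}\label{escape}
For $0<\eta<1$ and $f\in\cD$ with $\|f\|=1$,
\begin{equation}\label{esc}
\|Q_cf\|^2\leq27\eta+18\,\eta e^{1/\eta}\max_{s\in S_3}\|sf-f\| .
\end{equation}
\end{proposition}

\begin{proof}
Define $\Phi$ to be $\varphi(\Delta/\lambda)$ on $\cD^\lambda$ for $\lambda>0$, and zero on $\cD^0$. Then $0\leq\Phi\leq m$, where $m=2\eta e^{1/\eta}$. We claim that
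\begin{equation}\label{lyap}
\sum_{T\in\cT}\big(T^{-1}\Phi T-\Phi\big)\ \geq\ 4Q_c-108\eta .
\end{equation}
The projection $Q_c$ commutes with $\Lambda$, because $\Lambda$ preserves the blocks. So both sides of \eqref{lyap} preserve each $\cD^\lambda$, and we may check it on these spaces separately. On $\cD^0$ the left side vanishes, and so does $Q_c$ because $\Lambda\geq\Delta_c$.

Let $\lambda>0$. On $\cD^\lambda$ we have $T^{-1}\Phi T=\varphi(\Delta_T/\lambda)$. Fix $T$, and apply \eqref{taylor} on each of the joint eigenspaces in Lemma \ref{step}. This gives
$$
T^{-1}\Phi T-\Phi\ \geq\ \psi(\Delta/\lambda)\,\frac{\Delta_T-\Delta}{\lambda}-9\eta\qquad\text{on }\cD^\lambda .
$$
The factor $\psi(\Delta/\lambda)$ does not depend on $T$. Summing over $\cT$ and using \eqref{drift}, we find that the left side of \eqref{lyap} is at least $4\psi(\Delta/\lambda)-108\eta$. On the range of $Q_c$ in $\cD^\lambda$ we have $\Delta\leq2\Delta_c\leq2\lambda$, so $\psi(\Delta/\lambda)=1$ there. On the other blocks $\psi(\Delta/\lambda)\geq0$. Hence $\psi(\Delta/\lambda)\geq Q_c$, which proves \eqref{lyap}.

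Now put $\Phi'=\Phi-m/2$, an operator of norm at most $m/2$. As $\|Tf\|=\|f\|=1$,
$$
\langle\Phi Tf,Tf\rangle-\langle\Phi f,f\rangle
=\langle\Phi'(Tf-f),Tf\rangle+\langle\Phi'f,Tf-f\rangle\leq m\|Tf-f\| .
$$
Each $T$ is a product of at most three Nielsen moves, so $\|Tf-f\|\leq3\max_s\|sf-f\|$. Evaluating \eqref{lyap} at $f$ gives
$$
4\|Q_cf\|^2-108\eta\leq36m\max_{s\in S_3}\|sf-f\|,
$$
and this is \eqref{esc}.
\end{proof}

\section{Proofs of Theorems \ref{t1} and \ref{t2}}\label{s5}

We first show that for every compact group $K$, every unitary representation $(\sigma,V)$ of $\Gamma_3$ and every $f\in L^2(K^3;V)$,
\begin{equation}\label{three}
\max_{s\in S_3}\|sf-f\|\geq\varepsilon_0\|f-\Pi f\| .
\end{equation}

Suppose that $K$ is a Lie group. By density we may take $f\in\cD$. Since $\Pi$ commutes with $\Gamma_3$, replacing $f$ by $f-\Pi f$ does not increase the left side. So we may assume that $\Pi f=0$ and $\|f\|=1$. Define $Q_a$ and $Q_b$ in the same way as $Q_c$. The set $S_3$ is symmetric in the three letters and $\sigma$ was arbitrary, so \eqref{esc} holds for $Q_a$ and $Q_b$ too. On every block orthogonal to the range of $\Pi$ the largest frequency is positive, and hence
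$$
Q_a+Q_b+Q_c\geq1-\Pi .
$$
Adding the three inequalities \eqref{esc} with $\eta=1/108$, we get
$$
1\leq\frac34+\frac{e^{108}}{2}\max_{s\in S_3}\|sf-f\| .
$$
Since $\frac12e^{-108}>10^{-48}$, this proves \eqref{three} for Lie groups.

For a general compact group $K$, let $N$ range over the closed normal subgroups for which $K/N$ is a Lie group. By the Peter--Weyl theorem, the union of the invariant subspaces $L^2((K/N)^3;V)$ is dense in $L^2(K^3;V)$. The group $K^\circ$ maps onto $(K/N)^\circ$, so on each of these subspaces $\Pi$ agrees with the corresponding projection for $K/N$. Thus \eqref{three} holds on a dense set, and therefore everywhere.

\begin{proof}[Proof of Theorem \ref{t2}]
Let $I\subset\{1,\dots,n\}$ have three elements. Let $S_I\subset S_n$ consist of the moves with both indices in $I$, and put $\Pi_I=\prod_{i\in I}\Pi_i$. The set $S_I$ generates a copy of $\Gamma_3$. We have
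$$
L^2(K^n;V)=L^2(K^I;V'),\qquad V'=L^2(K^{n-3};V),
$$
where this copy of $\Gamma_3$ acts on $V'$ through $\sigma$. So \eqref{three} gives
$$
\sum_{s\in S_I}\|sf-f\|^2\geq\varepsilon_0^2\|f-\Pi_If\|^2\geq\frac{\varepsilon_0^2}{3}\sum_{i\in I}\|f-\Pi_if\|^2 .
$$
Each move belongs to $n-2$ of the sets $S_I$, and each index belongs to $(n-1)(n-2)/2$ of the sets $I$. Summing over $I$ proves the first inequality. The second holds because the $\Pi_i$ are commuting projections, so that $\sum_i(1-\Pi_i)\geq1-\Pi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
Take $\sigma$ to be the trivial representation on $\mathbb C$. For any compact $K$, Theorem \ref{t2} gives
\begin{equation}\label{dirichlet}
\langle(1-M)f,f\rangle=\frac1{8n(n-1)}\sum_{s\in S_n}\|sf-f\|^2\geq\frac\kappa n\|f-\Pi f\|^2,\qquad\kappa=\frac{\varepsilon_0^2}{48}.
\end{equation}
If $K$ is connected then $\Pi f$ is the mean of $f$, and the lower bound follows. For the upper bound, take a unit vector $f\in L^2_0(K^n)$ which depends only on $x_1$. A proportion $1-1/n$ of the moves fix $f$. For the others $\langle sf,f\rangle=0$, as one sees by integrating first over the multiplier $x_j$. Hence $\langle(1-M)f,f\rangle=1/n$.
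\end{proof}

We record three consequences.

\begin{corollary}
Let $K$ be a compact Lie group and $n\geq3$.
\begin{enumerate}
\item The ergodic components of $\Gamma_n$ on $K^n$ are the preimages of its orbits on the finite set $(K/K^\circ)^n$. The gap on such a component is at least the minimum of $\kappa/n$ and the gap on the finite orbit.
\item If $K$ is connected, then no subgroup of finite index in $\Gamma_n$ has almost invariant vectors in $L^2_0(K^n)$. In particular every such subgroup is strongly ergodic on $K^n$ and on the character variety $K^n/K$.
\item If $K$ is connected, put $A=(1+M)/2$ and fix $r>\frac12n\dim K$. For almost every $x\in K^n$ there is $B(x)<\infty$ such that, for all smooth $f$ and all integers $t\geq0$,
$$
\Big|A^tf(x)-\int f\Big|\leq B(x)\Big(1-\frac{\kappa}{2n}\Big)^{t/2}\|f\|_{H^r},
$$
where $\|\cdot\|_{H^r}$ is the Sobolev norm of order $r$.
\end{enumerate}
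\end{corollary}

\begin{proof}
Part (1) follows from \eqref{dirichlet}, since $M$ commutes with $\Pi$.

For (2), suppose that unit vectors $f_j\in L^2_0(K^n)$ are asymptotically invariant under a subgroup $\Gamma'$ of finite index. Take $V=\ell^2(\Gamma_n/\Gamma')$, and let $\gamma$ run over coset representatives. The vectors $\sum_\gamma\gamma f_j\otimes\delta_{\gamma\Gamma'}$ have a fixed positive norm, are killed by $\Pi$, and are asymptotically invariant under $\Gamma_n$. This contradicts Theorem \ref{t2}.

For (3), the norm of $A$ on $L^2_0(K^n)$ is at most $\theta=1-\kappa/(2n)$. Let $(f_j)$ be an orthonormal basis of $L^2_0(K^n)$ consisting of Laplace eigenfunctions, with eigenvalues $\mu_j>0$. By Weyl's law $\sum_j\mu_j^{-r}<\infty$. Hence the function
$$
B(x)^2=\sum_{t\geq0}\sum_j\theta^{-t}\mu_j^{-r}|A^tf_j(x)|^2
$$
has integral at most $\sum_t\theta^t\sum_j\mu_j^{-r}<\infty$, and so is finite almost everywhere. Expand $f-\int f$ in the basis $(f_j)$ and apply the Cauchy--Schwarz inequality.
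\end{proof}

Part (2) does not extend to the kernel of $\Gamma_n\to\SL_n(\mathbb Z)$. Its elements fix the point $(1,\dots,1)$ and have derivative equal to the identity there, so small balls about this point are almost invariant.

The method requires the frequencies to be unbounded, and Theorem \ref{t2} is empty when $K$ is finite. By \eqref{dirichlet}, whether the ergodic components of $\Gamma_3$ on $K^3$ have a gap that is uniform over all compact Lie groups, connected or not, is now equivalent to the same question for finite groups. We do not resolve that question here.

\begin{thebibliography}{KNO19}

\bibitem[BGS16]{BGS16} J.~Bourgain, A.~Gamburd and P.~Sarnak, Markoff surfaces and strong approximation: 1, arXiv preprint (2016).

\bibitem[Bur91]{Bur91} M.~Burger, Kazhdan constants for $\SL(3,\mathbb Z)$, J. Reine Angew. Math. 413 (1991), 36--67.

\bibitem[CDM26]{CDM26} S.~Cantat, C.~Dupont and F.~Martin-Baillon, Rigidity of the dynamics of $\Aut(F_n)$ on representations into a compact group, arXiv:2603.09456.

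\bibitem[DD25]{DD25} J.~DeWitt and D.~Dolgopyat, Conservative coexpanding on average diffeomorphisms, preprint (2025).

\bibitem[Fis06]{Fis06} D.~Fisher, $\operatorname{Out}(F_n)$ and the spectral gap conjecture, Int. Math. Res. Not. (2006); arXiv:math/0601050.

\bibitem[Gel08]{Gel08} T.~Gelander, On deformations of $F_n$ in compact Lie groups, Israel J. Math. 167 (2008), 15--26.

\bibitem[Gol07]{Gol07} W.~Goldman, An ergodic action of the outer automorphism group of a free group, Geom. Funct. Anal. 17 (2007), 793--805.

\bibitem[GL09]{GL09} F.~Grunewald and A.~Lubotzky, Linear representations of the automorphism group of a free group, Geom. Funct. Anal. 18 (2009), 1564--1608.

\bibitem[KKN21]{KKN21} M.~Kaluba, D.~Kielak and P.~Nowak, On property (T) for $\Aut(F_n)$ and $\SL_n(\mathbb Z)$, Ann. of Math. 193 (2021), 539--562.

\bibitem[KNO19]{KNO19} M.~Kaluba, P.~Nowak and N.~Ozawa, $\Aut(F_5)$ has property (T), Math. Ann. 375 (2019), 1169--1191.

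\bibitem[Lam63]{Lam63} J.~Lamperti, Criteria for stochastic processes II: passage-time moments, J. Math. Anal. Appl. 7 (1963), 127--145.

\bibitem[Lub11]{Lub11} A.~Lubotzky, Dynamics of $\Aut(F_n)$ actions on group presentations and representations, in \emph{Geometry, Rigidity, and Group Actions}, Univ. of Chicago Press, 2011; arXiv:1109.0155.

\bibitem[LP01]{LP01} A.~Lubotzky and I.~Pak, The product replacement algorithm and Kazhdan's property (T), J. Amer. Math. Soc. 14 (2001), 347--363.

\bibitem[McC89]{McC89} J.~McCool, A faithful polynomial representation of $\operatorname{Out}F_3$, Math. Proc. Cambridge Philos. Soc. 106 (1989), 207--213.

\bibitem[NO26]{NO26} \emph{Nielsen orbits and invariant measures in compact Lie groups}, arXiv:2612.18938.

\bibitem[Nit20]{Nit20} M.~Nitsche, Computer proofs for property (T), and SDP duality, arXiv:2009.05134.

\bibitem[Sha99]{Sha99} Y.~Shalom, Bounded generation and Kazhdan's property (T), Publ. Math. IH\'ES 90 (1999), 145--168.

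\end{thebibliography}
\end{document}
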